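\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bR}{\mathbb R}\newcommand{\bS}{\mathbb S}\newcommand{\bT}{\mathbb T}
\newcommand{\cM}{\mathcal M}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\ve}{\varepsilon}\newcommand{\p}{\partial}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}\DeclareMathOperator{\dv}{div}

\title{A non-K\"ahler shrinking Ricci soliton of cohomogeneity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is a complete four-dimensional gradient shrinking Ricci soliton which is not Einstein, not locally K\"ahler, and not locally a product. It is toric, with at most four fixed points, and arises as a smooth pointed limit of metrics on $\bS^2\times\bS^2$. We deform the soliton equation to one whose solution set is compact, and show that the product metric has the wrong Leray--Schauder index to be the only solution. The positive mass theorem prevents the additional solutions from degenerating to flat space or to a cylinder.
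\end{abstract}
\maketitle

\section{Introduction}

A gradient shrinking Ricci soliton, or shrinker, is a solution of $\Ric+\Hess f=g$. Shrinkers model the finite-time singularities of the Ricci flow. They are classified in dimensions two and three, and finding them is a central problem in dimension four.

Up to coverings, the complete smooth four-dimensional examples in the literature are Einstein metrics, products, and four K\"ahler solitons. The latter are due to Koiso and Cao \cite{Koi,Cao}, Wang-Zhu \cite{WZ}, Feldman-Ilmanen-Knopf \cite{FIK}, and Bamler-Cifarelli-Conlon-Deruelle \cite{BCCD}; Li-Wang \cite{LW} completed the K\"ahler classification. Buttsworth-Wood \cite{BW} recently found an irreducible non-K\"ahler, non-Einstein shrinker in dimension eight by a computer-assisted cohomogeneity one construction. In dimension four, cohomogeneity one yields nothing new; see \cite[\S1]{Tra}.

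Firester-Tsiamis \cite{FT} looked for further solitons among metrics with three properties:
\begin{equation}\label{eq:FT}
\begin{tabular}{ll}
(i)& a two-torus acts isometrically with cohomogeneity two,\\
(ii)& $W^+$ and $W^-$ have equal eigenvalues at every point,\\
(iii)& $W^+$ has a double eigenvalue, as it does for conformally K\"ahler metrics.
\end{tabular}
\end{equation}
Their new shrinkers are incomplete. Tran \cite{Tra} then proved that a complete toric shrinker conformal to a K\"ahler metric is K\"ahler, Einstein, or locally a product. We show that a complete example appears once (iii) is dropped.

\begin{theorem}\label{thm:main}
There is a complete, simply connected shrinker $(M^4,g,f)$ that is not Einstein, nowhere locally K\"ahler, and nowhere locally a product. It has the form
\[
g=g_\Sigma+a^2\,ds^2+b^2\,dt^2
\]
over a surface with corners $\Sigma$, and satisfies \emph{(i)} and \emph{(ii)} of \eqref{eq:FT}. Every compact subset of $M$ embeds in $\bS^2\times\bS^2$, and the torus action has at most four fixed points. Unless $M$ has more than one end, it is diffeomorphic to $\bS^2\times\bS^2$, to $(\bS^2\times\bS^2)\setminus\{\mathrm{pt}\}$, or to $\bR^4$.
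\end{theorem}

The proof does not decide among these possibilities; we expect one of the first two. If $M$ is compact, it answers the question of Tian and of Li-Sun on closed non-K\"ahler, non-Einstein shrinkers recorded in \cite[\S1]{Tra}. Otherwise it is a new non-compact shrinker.

The soliton is a limit of Ricci almost solitons in the sense of \cite{PRRS}. For $0<\ve\le\frac12$, consider
\begin{equation}\label{eq:E}
\Ric+\Hess f=\lambda g,\qquad \Delta f-|\nabla f|^2=-c,\qquad
\lambda:=e^{-\ve f},\quad c:=\frac{2(1-\ve)}{\ve}(1-\lambda).
\end{equation}
At $\ve=0$ this is the shrinker equation, with $c=2f$. The product $g_0$ of two unit spheres, with $f=0$, solves \eqref{eq:E} for every $\ve$. We work in a class $\cM$ of doubly warped metrics on $\bS^2\times\bS^2$ that are symmetric under the exchange of the factors.

\begin{theorem}\label{thm:second}
There is a $C^{2,1/2}$-neighborhood $\mathcal U$ of $(g_0,0)$ such that, for every small $\ve>0$, equation \eqref{eq:E} has a solution in $\cM$ outside $\mathcal U$. Every sequence of such solutions with $\ve\to0$, pointed at minima of $f$, subconverges smoothly to a shrinker as in Theorem~\ref{thm:main}.
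\end{theorem}

The extra solutions come from the infinitesimal solitonic deformations of $g_0$. Sun-Zhu \cite{SZ} proved that these are obstructed at third order, so that $g_0$ is isolated among shrinkers. We use the \emph{sign} of the obstruction in the diagonal direction. On $\mathbb{CP}^2$, the analogous deformations are unstable \cite{Kro}, and numerically they flow to the Feldman-Ilmanen-Knopf soliton \cite{GIKW}. Degree theory has previously been used to construct expanding solitons by Bamler-Chen \cite{BC}.

\section{Reduction of the soliton equation}

Let $X=\bS^2\times\bS^2$, with polar coordinates $(x,s)$ and $(y,t)$ on the factors. The class $\cM$ consists of the metrics
\begin{equation}\label{eq:ansatz}
g=e^{2\varphi}(dx^2+dy^2)+a^2ds^2+b^2dt^2,\qquad a=e^\alpha\sin x,\quad b=e^\beta\sin y,
\end{equation}
where $\varphi,\alpha,\beta$ are smooth functions on $\bT=(\bR/2\pi\mathbb Z)^2$, even in $x$ and in $y$, with
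\[
\varphi(y,x)=\varphi(x,y),\qquad \beta(x,y)=\alpha(y,x),\qquad \alpha=\varphi\ \text{ on }\{\sin x=0\}.
\]
These metrics are smooth on $X$. They are invariant under $O(2)\times O(2)$ and the exchange of factors $\iota$. The orbit space is the square $\Sigma=[0,\pi]^2$, four copies of which form a totally geodesic torus $\bT\subset X$. We write $A=\{a=0\}$ and $B=\{b=0\}$; each is a pair of opposite sides. The corners are the fixed points of the torus action. The map $\iota$ fixes $p_0=(0,0)$ and $p_1=(\pi,\pi)$ and exchanges the other two corners.

A \emph{solution} is a metric in $\cM$ and an invariant function $f$ satisfying \eqref{eq:E}. Put $G=|\nabla f|^2$, $\Delta_f=\Delta-\nabla_{\nabla f}$, and $dm=e^{-f}d\mathrm{vol}$. Since $c'=2(1-\ve)\lambda$, every solution satisfies
\begin{equation}\label{eq:basic}
R+G=c+4\lambda,\qquad \tfrac12\Delta_fG=|\Hess f|^2-(1-2\ve)\lambda G,\qquad \Delta_f\log a=\Delta_f\log b=-\lambda.
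\end{equation}

\subsection{Reduction via a Hopf differential}
For $\hat g=e^{-f}g\in\cM$, equation \eqref{eq:E} becomes
\begin{equation}\label{eq:hat}
\Ric(\hat g)=\tfrac12df\otimes df+\Lambda(f)\hat g,\qquad \Delta_{\hat g}f=2\Lambda'(f),\qquad \Lambda:=(\lambda-\tfrac c2)e^f,\quad 2\Lambda'=-ce^f.
\end{equation}
In this subsection, \eqref{eq:ansatz} describes $\hat g$ and all derivatives are Euclidean. Set
\[
w=ab,\quad U=\log|a/b|,\quad \psi=\alpha+\beta,\quad \chi=\alpha-\beta,\quad D^\pm=\cot x\,\p_x\pm\cot y\,\p_y,\quad \Delta_k=\p_x^2+\p_y^2+kD^+.
\]
The two fiber components of \eqref{eq:hat} and the equation for $f$ read $\Delta_0w=-2\Lambda e^{2\varphi}w$, $\dv(w\nabla U)=0$, and $\dv(w\nabla f)=2\Lambda'e^{2\varphi}w$. Equivalently,
\begin{equation}\label{eq:three}
\begin{aligned}
\Delta_2\psi+|\nabla\psi|^2-2+2\Lambda e^{2\varphi}&=0,\\
\Delta_1\chi+D^-\psi+\nabla\psi\cdot\nabla\chi&=0,\\
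\Delta_1f+\nabla\psi\cdot\nabla f-2\Lambda'e^{2\varphi}&=0.
\end{aligned}
\end{equation}
The trace and the trace-free part of the base component are $\eta=0$ and $H=0$, where $\p=\frac12(\p_x-i\p_y)$ and
\begin{align*}
\eta&:=\Delta_0\varphi-\tfrac12(D^+\psi-D^-\chi)-\tfrac14\left(|\nabla\psi|^2-|\nabla\chi|^2-|\nabla f|^2\right),\\
H&:=b\,\p^2a+a\,\p^2b-2\,\p\varphi\,\p w+\frac w2(\p f)^2
=\p^2w-2\,\p\varphi\,\p w-\frac{(\p w)^2}{2w}+\frac w2\left((\p U)^2+(\p f)^2\right).
\end{align*}
Differentiating the last expression and substituting \eqref{eq:three} gives the Bianchi identity
\begin{equation}\label{eq:bianchi}
\bar\p H=-\tfrac12\eta\,\p w.
\end{equation}

This system is overdetermined, so we introduce two multipliers. For $j=0,1$, let $Z_j$ be the odd elliptic function on $\bT$ with simple poles of residue $2$ at $p_j$ and residue $-1$ at $(0,\pi)$ and $(\pi,0)$. The function $\omega_j=\operatorname{Im}(Z_j\,\p w)$ is continuous, even in each variable, and symmetric. It is non-zero at $p_j$ and zero at $p_{1-j}$, so $\omega_0,\omega_1$ are linearly independent. With $\varpi=\exp(-1/(\sin^2x+\sin^2y))$, we impose
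\begin{equation}\label{eq:mult}
\eta-\varpi(\mu_0\omega_0+\mu_1\omega_1)=0,\qquad (\psi-2\varphi)(p_0)=(\psi-2\varphi)(p_1)=0.
\end{equation}
Let $\mathcal B^k$ be the space of tuples $(\psi,\chi,f,\varphi,\mu)$ of even $C^{k,1/2}$ functions and $\mu\in\bR^2$, with $\chi$ antisymmetric and $\psi,f,\varphi$ symmetric. The left sides of \eqref{eq:three} and \eqref{eq:mult} define a map $\cF_\ve:\mathcal B^2\to\mathcal B^0$ which is smooth, also in $\ve\in\bR$. The product metric corresponds to $0$.

\begin{proposition}\label{prop:reduction}
The map $\cF_\ve$ is the sum of a fixed linear isomorphism and a compact map. Its zeros are precisely the solutions, with $\mu=0$.
\end{proposition}
\begin{proof}
Even functions on $\bT$ are the $O(k+1)\times O(k+1)$-invariant functions on $\bS^{k+1}\times\bS^{k+1}$, with equivalent H\"older norms, and $\Delta_k$ is the Laplacian of that manifold. Hence
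\[
\left((\Delta_2-1)\psi,\ (\Delta_1-1)\chi+D^-\psi,\ (\Delta_1-1)f,\ (\Delta_0-1)\varphi-\tfrac12(D^+\psi-D^-\chi),\ \mu\right)
\]
is a triangular isomorphism. The remaining terms have order at most one, so they are compact, and zeros are smooth by bootstrapping.

Consider a zero. Since $H$ vanishes at all four corners, $\int_\bT Z_j\,\bar\p H=0$. By \eqref{eq:bianchi}, $\int\eta\,\omega_j=0$, so $\int\varpi(\mu_0\omega_0+\mu_1\omega_1)^2=0$. Thus $\mu=0$ and $\eta=0$. Now $H$ is holomorphic on $\bT$ and has a zero, so $H=0$. On $\{\sin x=0\}$ we have $\operatorname{Im}H=-\frac12w_x(\alpha-\varphi)_y$. Therefore $\alpha-\varphi$ is constant on each of these circles, and it vanishes by \eqref{eq:mult}. The converse is immediate.
\end{proof}

\subsection{Equations for the Weyl tensor}
We return to $g$. The flow of $\nabla f$ produces a solution of $\p_tg=-2\Ric+2\lambda g$, so the usual evolution equations give
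\begin{equation}\label{eq:curv}
\begin{aligned}
\Delta_fW&=2\lambda W+W*W+q(\mathring\Ric),\\
\Delta_f\Ric&=2\lambda\Ric-2\Rm(\Ric)+2\Hess\lambda+(\Delta\lambda)g.
\end{aligned}
\end{equation}
Here $q$ is a constant multiple of the Weyl part of the Kulkarni--Nomizu square. It vanishes if $\Ric$ has a triple eigenvalue. Commuting derivatives of $f$ gives the identity of Cao-Chen \cite{CC},
\begin{equation}\label{eq:D}
f_iR_{jk}-f_jR_{ik}\equiv \mathrm{const}\cdot\nabla_lW_{ijkl}+\mathrm{const}\cdot W_{ijkl}f_l
\qquad\text{modulo tensors }\theta_ig_{jk}-\theta_jg_{ik}.
\end{equation}
Where $df\ne0$, let $E$ be the part of $\Ric$ orthogonal to $g$ and $df\otimes df$. The left side of \eqref{eq:D} determines $E$, so $E$ is a linear expression in $W$ and $\nabla W$. Consequently $W$ solves a homogeneous linear elliptic system there, and
\begin{equation}\label{eq:weyl}
|E|\le C\left(|W|+\frac{|\nabla W|}{|\nabla f|}\right),\qquad
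|\Delta_fW-2\lambda W|\le C|\Rm|\left(|W|+\frac{|\nabla W|}{|\nabla f|}\right).
\end{equation}
The same formulas hold for steady solitons, with $\lambda=0$.

\subsection{Proof outline}
In Section~\ref{sec:rigid} we show that $g_0$ is the only Einstein metric in $\cM$, and that near $g_0$ the degree of $\cF_\ve$, for small $\ve>0$, is opposite to the index of $g_0$. We also characterize the Bryant soliton. Section~\ref{sec:compact} proves compactness for $\ve\ge\ve_0>0$, which makes the total degree constant. It then produces a complete limit as $\ve\to0$, and shows that this limit is neither $\bR^4$ nor $\bS^3\times\bR$. The theorems are proved in Section~\ref{sec:proofs}.

\section{Rigidity results}\label{sec:rigid}

\subsection{Einstein metrics}
Compact toric Einstein four-manifolds are studied in \cite{LS,BL}. The case we need follows from concavity of the action in Weyl-type coordinates, a device familiar from the work of Brill and Dain on axisymmetric initial data.

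\begin{proposition}\label{prop:einstein}
The only metric in $\cM$ with $\Ric=g$ is $g_0$.
\end{proposition}
\begin{proof}
Let $g,g'$ be two such metrics, with area functions $w,w'$. The metric $g''=(w/w')g'\in\cM$ has area function $w$. Denote the three volumes by $V,V',V''$. The total scalar curvature of \eqref{eq:ansatz} is
\[
\mathcal E=4\pi^2\int_\Sigma\Big(-2w\Delta_0\varphi-2\Delta_0w+\frac{|\nabla w|^2}{2w}-\frac w2|\nabla U|^2\Big)\,dx\,dy.
\]
It is concave along the segment $(\varphi+\tau\zeta,\psi,\chi+\tau\xi)$ in $\cM$ from $g$ to $g''$, strictly unless the antisymmetric function $\xi$ vanishes. Since $\Ric(g)=g$, its derivative at $\tau=0$ is $4\int\zeta\,d\mathrm{vol}_g$. By Obata's theorem and the solution of the Yamabe problem, $g'$ is, up to scale, the unique minimizer of the Yamabe functional in its conformal class \cite{Sch}. Together with Jensen's inequality, this gives
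\[
4\sqrt{V'V''}\le\mathcal E(g'')\le4V+4\int\zeta\,d\mathrm{vol}_g\le4\Big(V\int e^{2\zeta}d\mathrm{vol}_g\Big)^{1/2}=4\sqrt{VV''}.
\]
By symmetry $V=V'$, so equality holds throughout. Then $\zeta=\xi=0$, and $g=g''$ is a constant multiple of $g'$. Hence $g=g'$.
\end{proof}

\subsection{Bifurcation at the product metric}
The following computation is a version, with a parameter, of the third-order obstruction in \cite{SZ}.

\begin{proposition}\label{prop:pitchfork}
For $0<\ve\le\frac12$, the origin is a non-degenerate zero of $\cF_\ve$, whose index $i_0=\pm1$ is independent of $\ve$. There is a neighborhood $\mathcal U$ of $0$ in which, for all small $\ve>0$, the map $\cF_\ve$ has exactly three zeros, of indices $i_0,-i_0,-i_0$.
\end{proposition}
\begin{proof}
The linearization at $0$ is the direct sum of $f\mapsto\Delta_1f+2(1-\ve)f$ and an operator in the other variables that does not depend on $\ve$. By the linearized proof of Proposition~\ref{prop:reduction}, an element in the kernel of the latter has $\mu=0$ and defines a smooth tensor $h$ with $\Ric'(h)=h$. The product has no infinitesimal Einstein deformations \cite[\S3]{SZ}, so $h=\mathcal L_Yg_0$, with $Y$ invariant after averaging. Then $Y$ restricts to a conformal field on the flat torus $\bT$ which is invariant under the reflections. Thus $Y=0$.

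Write $u=\cos x$ and $v=\cos y$. On symmetric functions, $-\Delta_1$ has eigenvalues $0,2,4,\dots$, and the eigenvalue $2$ is simple, with eigenfunction $f_1=u+v$. This proves the first assertion. By the Crandall--Rabinowitz theorem \cite{CR}, the non-trivial zeros near $(0,\ve=0)$ form a smooth curve
\[
f=rf_1+r^2f_2+r^3f_3+\dots,\qquad \hat g=g_0+r^2h+\dots,\qquad \ve=\ve_1r+\ve_2r^2+\dots.
\]
We have $\Lambda=1-\frac12f^2+\dots$ and $2\Lambda'=-2(1-\ve)f-2f^2-f^3+O(f^4+|\ve|f^2)$. At order $r^2$, equation \eqref{eq:hat} reads
\[
(\Delta+2)f_2=2\ve_1f_1-2f_1^2,\qquad \Ric'(h)-h=\tfrac12df_1\otimes df_1-\tfrac12f_1^2g_0.
\]
Hence $\ve_1=0$ and $f_2=\frac12(u^2+v^2)+2uv-1$, modulo $f_1$.

Write $g_0=g_1+g_2$. For $h=2pg_1+2qg_2$, the first diagonal block of $\Ric'(h)$ is $-(\Delta p)g_1-2\Hess_1q$, the second is analogous, and the mixed block is $-d_1d_2(p+q)$. The equation for $h$ is therefore solved by
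\[
p=\tfrac18(1-v^2-2uv),\qquad q=\tfrac18(1-u^2-2uv).
\]
At order $r^3$, with $\Delta'$ the variation of the Laplacian in the direction $h$,
\begin{equation}\label{eq:third}
(\Delta+2)f_3+\Delta'f_1=2\ve_2f_1-4f_1f_2-f_1^3.
\end{equation}
Changing $h$ by $\mathcal L_Yg_0$ changes $\Delta'f_1$ by $-(\Delta+2)Yf_1$, which is orthogonal to $f_1$. So we may use the explicit solution, for which
\[
\Delta'f_1=4pu+2(1-u^2)q_u+4qv+2(1-v^2)p_v.
\]
The variables $u,v$ are independent and uniform on $[-1,1]$, and the relevant averages are
\[
\langle f_1\Delta'f_1\rangle=-\tfrac{16}{45},\qquad \langle f_1^2\rangle=\tfrac23,\qquad \langle f_1^2f_2\rangle=\tfrac4{45},\qquad \langle f_1^4\rangle=\tfrac{16}{15}.
\]
Pairing \eqref{eq:third} with $f_1$ gives $-\frac{16}{45}=\frac43\ve_2-\frac{16}{45}-\frac{16}{15}$, so
\[
\ve_2=\tfrac45>0.
\]
The Lyapunov--Schmidt reduction of $\cF_\ve$ is thus a non-vanishing multiple of $r(\ve-\frac45r^2+O(r^3))$. For small $\ve>0$ it has three simple zeros, and their indices alternate.
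\end{proof}

\subsection{Steady solitons with an almost conformally flat end}
The next statement is close to Brendle's uniqueness theorem \cite{Bre}. The use of the positive mass theorem to characterize the Bryant soliton, after Bunting and Masood-ul-Alam, appears in Chan-Lai \cite{CL}. We prove the form that we need.

\begin{proposition}\label{prop:bryant}
There is $\delta>0$ with the following property. Let $(N^4,g,f)$ be complete, with $\Ric+\Hess f=0$, $R\ge0$, and $R+G=1$. Suppose that $f\to-\infty$ at infinity, and that for $f\ll0$ each level set is a three-sphere on which $|\Rm|\le\delta$ and $|W|\le Ce^{3f/4}$. Then $N$ is the Bryant soliton.
\end{proposition}
\begin{proof}
Write the Bryant soliton as $g_B=dr^2+\xi(r)^2g_{\bS^3}$, with $f=0$ at the tip. We use its standard properties \cite[Ch.~1]{Chow}. On it, $G=P(f)$ for a decreasing diffeomorphism $P:(-\infty,0]\to[0,1)$. The radial eigenvalue $P'/2$ of $\Hess f$ is a function $h_B(R)$, with $h_B\asymp-R^2$ and $dh_B/dR\to0$ as $R\to0$. Also $\xi\asymp\sqrt r$ at infinity.

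\smallskip\noindent\textbf{Step 1: asymptotics.}
By \eqref{eq:weyl} and elliptic estimates, $W$, $E$ and all their derivatives are $O(e^{3f/4})$. Let $h=\Hess f(\nabla f,\nabla f)/G=\langle\nabla G,\nabla f\rangle/2G$. The tangential gradient of $G$ is $-2E(\nabla f)$, and the level sets have diameter $O(e^{C\delta|f|})$. So $G$ and $h$ are constant on level sets up to $O(e^{2f/3})$. Along a gradient line parametrized by $f$, the formula $\Delta_fG=2|\Hess f|^2$ becomes
\[
R'=-2h,\qquad Gh'=h+h^2+\tfrac13(R+h)^2+O(e^{2f/3}).
\]
The difference $d=h-h_B(R)$ then satisfies $d'=(1+o_\delta(1))d+O(e^{2f/3})$. Integrating towards $f=-\infty$ gives $d=O(e^{2f/3})$. Thus $R'=O(R^2)+O(e^{2f/3})$, and either $R=O(e^{2f/3})$ or $R\ge1/(C|f|)$. In the first case the whole curvature decays exponentially and the level metrics converge to a flat metric on $\bS^3$, which is impossible. So the second case holds, and $R>0$ on $N$ by the strong maximum principle.

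The smooth function $\sigma=f-P^{-1}(G)$ has $\sigma'=-d/h_B=O(f^2e^{2f/3})$, and its oscillation on level sets obeys the same bound. After adding a constant to $f$, it decays exponentially. Therefore $G$ and $\Hess f$ agree with their values on $g_B$, at the same level of $f$, up to exponentially small errors. By interpolation, this also holds with derivatives. It follows that $\xi^{-2}$ times the level metric converges exponentially along the gradient lines. The limit has curvature one by the Gauss equation. Hence $g-g_B$ decays exponentially in $r$, with derivatives.

\smallskip\noindent\textbf{Step 2: $G\le P(f)$.}
On $g_B$, the Hessian of $f$ is $H_B=-\frac{1-G}4g+\nu(G)(df\otimes df-\frac G4g)$ for a function $\nu$ smooth on $[0,1)$. Define $H_B$ on $N$ by the same formula. It has the same trace as $\Hess f$, and $\nabla G=2h_B(\nabla f-\nabla\sigma)$. So
\[
|\Hess f|^2\ge|H_B|^2+2\langle\Hess f-H_B,H_B\rangle=|H_B|^2-2\nu h_B\langle\nabla\sigma,\nabla f\rangle.
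\]
Substitute these two relations into
\[
\Delta_f\sigma=-1-2(P^{-1})'|\Hess f|^2-(P^{-1})''|\nabla G|^2,\qquad (P^{-1})'<0.
\]
The terms without $\nabla\sigma$ cancel, because $\sigma\equiv0$ on $g_B$. Thus $\Delta_f\sigma\ge-C|\nabla\sigma|$ locally, and $\sigma\le0$ by the maximum principle. In particular $f\le\sigma\le0$ and $G=P(f-\sigma)\le P(f)$.

\smallskip\noindent\textbf{Step 3: conformal change.}
Define $\Omega(f)>0$ by $\p_r\log\Omega=(1-\xi_r)/\xi$, so that $\Omega^2g_B$ is Euclidean. The Euclidean radius is $e^{O(\sqrt r)}$. By Step 1, $\tilde g=\Omega(f)^2g$ is complete and asymptotically flat to infinite order, so its mass vanishes. Its scalar curvature is given by
\[
\Omega^3\tilde R=(1-G)(\Omega+6\Omega')-6\Omega''G=\Big(1-\frac GP\Big)(\Omega+6\Omega'),
\]
since the middle expression is affine in $G$ and vanishes at $G=P$. The sign of $\Omega+6\Omega'$ is that of $Y=\xi|\nabla f|-6(1-\xi_r)$ on $g_B$. If $K_1,K_2$ are the radial and tangential sectional curvatures of $g_B$, then
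\[
Y_r=2\xi(K_2-K_1),\qquad \big(\xi^4(K_2-K_1)\big)_r=-\tfrac16\xi^4R_r\ge0.
\]
So $Y\ge0$ and $\tilde R\ge0$. By the positive mass theorem \cite{Sch}, $\tilde g$ is flat. A complete, non-flat, locally conformally flat steady gradient soliton is the Bryant soliton \cite{CC}.
\end{proof}

\section{Compactness}\label{sec:compact}

In this section $(g,f)$ is a solution with $0<\ve\le\frac12$, and $o$ is a minimum point of $f$. Since $\int c\,dm=0$, we have $f(o)\le0$. Constants are independent of the solution and of $\ve$ unless indicated.

\subsection{The potential}
\begin{lemma}\label{lem:potential}
We have $R>0$, $\lambda\le2$, $f\ge-2$, $c\ge-4$, and $G\le\min\{c+8,\,2f+10,\,2/\ve\}$. If $\ve\ge\ve_0$, then $f\le C(\ve_0)$. If $\ve=\frac12$, then $f=0$.
\end{lemma}
\begin{proof}
The last claim follows by integrating the Bochner formula in \eqref{eq:basic}. For $S_\gamma=(\gamma-2)\lambda-\Delta f=R-(6-\gamma)\lambda$, that formula gives
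\begin{equation}\label{eq:S}
\Delta_fS_\gamma=\ve\big(\gamma(1+\ve)-6\big)\lambda G+(2-\gamma\ve)\lambda\Delta f-2|\Hess f|^2.
\end{equation}
Let $S=S_\gamma$ with $\gamma=6/(1+2\ve)$. Using $|\Hess f|^2\ge\frac14(\Delta f)^2$, we get $\Delta_fS\le\frac12S\Delta f$. Since $\Delta f>0$ where $S<0$, the function $S$ has no negative minimum. So $S\ge0$ and $R>0$. The other pointwise bounds follow from \eqref{eq:basic} and
\begin{equation}\label{eq:SG}
S+G=\frac{2(1-\ve)}\ve\Big(1-\frac\lambda{1+2\ve}\Big).
\end{equation}

For $S'=S+\ve\lambda$, equation \eqref{eq:S} gives, with a constant $\theta\in[0,2]$,
\[
\Delta_fS'\le-\ve^2\lambda G+\theta\lambda\Delta f-\tfrac12(\Delta f)^2\le-\ve^2\lambda G+2\lambda^2.
\]
At a minimum of $S'$ we have $G\le2\lambda/\ve^2\le2S'/\ve^3$, so \eqref{eq:SG} gives $\min S'\ge\ve^3/2$. Where $\lambda\le\ve^3/20$, we have $\Delta f\le5\lambda-S'\le-S'/2$, and hence $\Delta_f\log S'\le-\ve^3/16$. As $c\le2/\ve$, the function $\log S'-\ve^4f/64$ is strictly $\Delta_f$-superharmonic there. Its minimum is therefore attained where $\lambda>\ve^3/20$. Since $S'\le2/\ve+1$, this bounds $f$ in terms of $\ve_0$.
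\end{proof}

The function $v=\log b$ satisfies $|\Hess v|\ge|\nabla v|^2$, by evaluation on the unit vector along $\p_t$. Hence $\frac12\Delta_f|\nabla v|^2\ge|\nabla v|^4-|\nabla\lambda||\nabla v|$. The Cheng--Yau cutoff argument, with the weighted Laplacian comparison of \cite{WW}, gives the scale-invariant estimate
\begin{equation}\label{eq:grad}
|\nabla\log b|^2(z)\le C\sup_{B_{2r}(z)}\left(r^{-2}+r^{-1}|\nabla f|+|\nabla\lambda|^{2/3}\right)\qquad\text{if }B_{2r}(z)\cap B=\emptyset.
\end{equation}
The same holds for $a$ and $A$.

\begin{lemma}\label{lem:distance}
\emph{(i)} If $\ve\ge\ve_0$, the diameter is at most $C(\ve_0)$. For each $F$, if $\ve\le\ve(F)$, then $\{f\le F\}\subset B_{C(F)}(o)$.

\emph{(ii)} For small $\ve$, we have $m(X\setminus B_r(o))\le Ce^{-r}m(B_1(o))$.

\emph{(iii)} Both $A$ and $B$ meet $B_C(o)$.
\end{lemma}
\begin{proof}
We argue as in \cite{HM}. Along a minimizing geodesic, apply the second variation formula with the function $\phi$ that equals $1$ except on the two unit end intervals, where it decreases linearly to $0$. Integrating $\Hess f$ by parts gives $\int\phi^2\lambda\le6+2\sup|\nabla f|$, the supremum being taken over the end intervals. Since $\sqrt{f+5}$ is uniformly Lipschitz, $\lambda\ge\frac12$ on $B_{r_\ve}(o)$, where $r_\ve\to\infty$ as $\ve\to0$. With Lemma~\ref{lem:potential}, this proves (i).

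For $r=d(o,\cdot)\ge1$ we have $\Delta_fr\le C-\int_1^r\lambda$, which gives (ii). If $A$ misses $B_{r+3}(o)$, take a cutoff $\phi$ between $B_r(o)$ and $B_{r+1}(o)$. For small $\ve$, \eqref{eq:basic} and \eqref{eq:grad} give
\[
\tfrac12m(B_1(o))\le\int\phi\lambda\,dm=\int\langle\nabla\phi,\nabla\log a\rangle\,dm\le Cre^{-r}m(B_1(o)).
\]
This bounds $r$. For the remaining $\ve$, (iii) follows from (i).
\end{proof}

\subsection{Curvature and volume}
\begin{lemma}\label{lem:volume}
Suppose that a path in $\Sigma$ of length at most $D$ joins $A$ to $B$, and that $|\Rm|\le1$ over its unit neighborhood. Then the part of $X$ over this neighborhood has diameter at most $C(D)$ and volume at least $C(D)^{-1}$.
\end{lemma}
\begin{proof}
On $\bT$ we have $|\Hess a|\le C|a|$, and $|\nabla a|=1$ on $A$. So $a^2+|\nabla a|^2$ is bounded above and below near the path, and similarly for $b$. This bounds the diameter. The injectivity radius of $\bT$ at the endpoint on $A$ is bounded below. Otherwise a deck transformation of a local cover, which preserves $a$, would close up the geodesic $\{a=0\}$ after a short length. But $b$ has two simple zeros on that geodesic and satisfies $|b''|\le C|b|$. Finally, $|ab|$ is bounded below on a definite part of a small disc about this endpoint, and the volume element is $ab\,dA\,ds\,dt$.
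\end{proof}

\begin{proposition}\label{prop:curvature}
We have $|\Rm|\le C(c+9)$ and $\operatorname{Vol}B_1(o)\ge C^{-1}$.
\end{proposition}
\begin{proof}
The second bound follows from the first by Lemmas~\ref{lem:distance} and~\ref{lem:volume}. The function $\varrho=(c+9)^{-1/2}$ is $1$-Lipschitz, and $|\nabla f|\le\varrho^{-1}$. By \eqref{eq:hat}, curvature bounds at scales below $\varrho$ imply bounds on all derivatives. Blow-ups at scales much smaller than $\varrho$ are Ricci-flat, on local covers if they collapse.

\smallskip\noindent\textbf{Step 1: $|\Rm|\le C\min\{\varrho,d_*\}^{-2}$, where $d_*$ is the distance to the corners.}
Otherwise, along a sequence of solutions, choose $z_i$ maximizing $|\Rm|\min\{\varrho,d_*\}^2$ and rescale so that $|\Rm|(z_i)=1$. The curvature is then bounded on balls of radii tending to infinity, and the corners escape to infinity.

If $d(z_i,B)\to\infty$, then $\log b$ becomes constant by \eqref{eq:grad}. The local limit is a Ricci-flat product of a line and a three-manifold, hence flat, which is a contradiction. The same applies to $A$. So a shortest segment from $A$ to $B$ in $\Sigma$ has bounded length. By Lemma~\ref{lem:volume} there is no collapse, and the hypersurface over this segment has bounded diameter. It has a corner on each side. Minimizing geodesics between these corners converge to a line. By the Cheeger--Gromoll theorem the limit is again flat, a contradiction.

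\smallskip
Now suppose that $|\Rm|\varrho^2$ is unbounded. Rescale at its maximum points by the curvature scale $\ell_i\to0$. By Step 1 and Lemma~\ref{lem:volume}, we obtain a complete, non-flat, Ricci-flat limit $N$ that contains a corner and has quadratic curvature decay. It is non-compact, since it has a Killing field with a zero. It has one end by the splitting theorem. There are two cases.

\smallskip\noindent\textbf{Step 2: the boundary component through that corner is non-compact.}
If this component contains more than one corner, then it contains $p_0$ or $p_1$, and $\iota$ reverses it. So in all cases one of its ends lies in $A$ and the other in $B$.

For large $r$, remove from $\Sigma$ the closed ball of rescaled radius $r$ about the corner, and consider the component containing the end of $N$. Since $\Sigma$ is a disc, the frontier of this component is connected. It meets $A$ and $B$, and by Bishop--Gromov it is covered by boundedly many balls of radius $r/10$. Lemma~\ref{lem:volume}, applied at scale $r/C$, shows that $N$ has Euclidean volume growth.

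A tangent cone at infinity is a Ricci-flat metric cone, smooth away from its vertex, hence flat. On its base, $\Hess a=\Hess b=0$, and $\nabla a,\nabla b$ are orthonormal. So the base is a quadrant and the cone is $\bR^4$. Then $N$ is flat by Bishop--Gromov, a contradiction.

\smallskip\noindent\textbf{Step 3: all of $\p\Sigma$ remains in the limit.}
Such Ricci-flat spaces exist (the periodic Schwarzschild solutions of Myers and Korotkin-Nicolai), so this case needs a global argument. The base of $N$ is planar, with one boundary circle and one end. It has quadratic area growth, by the curvature decay and the covering argument above. It is therefore conformally a punctured disc, and the positive harmonic function $ab$, which vanishes on the boundary, tends to infinity at the puncture.

Return to the original scale. By \eqref{eq:basic}, $\log(ab)$ is $\Delta_f$-superharmonic. Hence, for any $K$ and large $i$, we have $ab\ge K\ell_i^2$ outside a collar of $\p\Sigma$ of area $O_K(\ell_i^2)$. On the other hand, integrating $\Delta_f\log a=-\lambda$ gives
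\[
\int_X\lambda\,dm=2\pi\int_Ae^{-f}\le C\ell_i^2.
\]
Thus the area of $\Sigma\cap B_r(o)$ tends to zero for each $r$. The boundary $\p\Sigma$ shrinks to a point at bounded distance from $o$.

The diameter does not tend to zero. Indeed, $f$ is non-constant by Proposition~\ref{prop:einstein}, and $c'\le4$, so the first eigenvalue of $-\Delta_f$ is at most $4$. It is at least $\pi^2/\mathrm{diam}^2$ because $\Ric+\Hess f\ge0$ \cite{BQ}. Away from $\p\Sigma$, the base collapses with locally bounded curvature by Step 1, so it is locally a thin cylinder. Its short circles separate the disc $\Sigma$, so the distance from $\p\Sigma$ cannot have a maximum there. Consequently the diameter tends to infinity, and $\ve\to0$.

Passing to local covers along a ray, and normalizing $a,b$ by constants, we obtain a shrinker
\[
dr^2+\sum_{j=1}^3e^{2u_j(r)}d\theta_j^2,\qquad r>1,
\]
with $R\ge0$ and potential $f(r)$. With $\kappa=f-\sum u_j$, its equations are
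\[
(e^{-\kappa}u_j')'=-e^{-\kappa},\qquad \kappa''=1+\sum(u_j')^2.
\]
If some $e^{-\kappa}u_j'$ had a non-zero limit, then $\kappa''\ge C^{-1}e^{2\kappa}$ would force blow-up at finite $r$. So all the $u_j'$ equal $u':=e^\kappa\int_r^\infty e^{-\kappa}$. The condition $R\ge0$ now says that $e^{2u}$ is concave, whence $u'\le1/(2(r-1))$. Then $\kappa'=r+O(1)$, and the formula for $u'$ gives $ru'\to1$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:compact}
Solutions with bounded diameter are bounded in every $\mathcal B^k$. This applies in particular to all solutions with $\ve\ge\ve_0$. Any sequence of solutions with $\ve\to0$, pointed at $o$, subconverges smoothly and equivariantly to a complete shrinker.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:curvature}, the geometry and $f$ are bounded with all derivatives on balls about $o$. The generators of the torus action are bounded there too, and $d(o,\iota o)\le C$ by Lemma~\ref{lem:distance}. This gives the last assertion. If the diameter is bounded, then $(\bT,g)$ has bounded geometry and diameter, so its uniformizing factor $\varphi$ is bounded in every $C^k$. So are $a$ and $b$. Since $a^2+|\nabla a|^2$ is bounded below, a limit of the functions $a$ is positive for $0<x<\pi$ and has simple zeros on $A$. Hence $\alpha$ and $\beta$ are bounded as well.
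\end{proof}

\subsection{Flat and cylindrical limits}
All of the topology of $X$ could conceivably escape to infinity as $\ve\to0$. We exclude the two standard limits that this could produce.

\begin{proposition}\label{prop:exclude}
The limit in Lemma~\ref{lem:compact} is neither $\bR^4$ nor $\bS^3\times\bR$.
\end{proposition}
\begin{proof}
Suppose otherwise. The limit potential is $\frac12|z|^2-2$ on $\bR^4$, or $\frac12(z^2-1)$ on the cylinder of radius $\sqrt2$. Fix a small $\delta>0$ and then a large $F_0$. Let $F_i$ be the first level above $F_0$ containing a point $z_i$ with $|\Rm|\ge\delta c$. This level exists, since $R>c$ at the maximum of $f$. By Lemma~\ref{lem:distance}, $F_i\to\infty$. As $f$ has no positive local minimum, on $\{F_0\le f\le F_i\}$ we have
\[
|\Rm|\le\delta c,\qquad |\Hess f|\le C\delta c,\qquad G=(1+O(\delta))c.
\]
Put $c_i=c(F_i)\le2F_i$ and $\sigma_i=c_ie^{-3F_i/4}$.

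In the flat case let $T=W$. In the cylindrical case, on bounded sets, let $n\approx\p_z$ be the unit eigenvector for the simple Ricci eigenvalue. Let $E_0$ be the trace-free part of $\Ric$ on $n^\perp$, and put $T=(W,E_0)$.

\smallskip\noindent\textbf{Step 1: the equation for $T$ near the cylinder.}
Write $\cO$ for expressions that are linear in $(T,\nabla T)$, with coefficients bounded in every $C^k_{\rm loc}$. Write $\Ric-\frac R6g=\rho_0g+\rho_1n\otimes n+E_0$, where $\rho_1\to-1$.

By \eqref{eq:D}, the component $(\nabla f)^\perp$ orthogonal to $n$ is $\cO$. So is $(\nabla R)^\perp$, because $\nabla R=2\Ric(\nabla f)+6\nabla\lambda$. The Cotton tensor $d^\nabla(\Ric-\frac R6g)$ is $\cO$. Its components in $n^\perp$ give $(\nabla\rho_0)^\perp=\cO$, and hence $(\nabla\rho_1)^\perp=\cO$. Its remaining components then give
\begin{equation}\label{eq:n}
\nabla n=\vartheta\,(g-n\otimes n)+\cO,\qquad \vartheta\to0.
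\end{equation}
So the trace-free $n^\perp$-parts of $\Delta_f(\rho_1n\otimes n)$ and of $\Hess\lambda$ are $o(1)\cO$. Equations \eqref{eq:curv} become
\begin{equation}\label{eq:T}
\Delta_fT=2T-\mathcal QT+o(1)\cO,
\end{equation}
where $\mathcal Q$ linearizes Hamilton's curvature ODE at the cylinder. If $T_+,T_0,T_-$ are the trace-free parts of the three blocks of the curvature operator on $\Lambda^+\oplus\Lambda^-$, then $\mathcal Q(T_+,T_0,T_-)=(T_0,\frac12(T_++T_-),T_0)$. This map is self-adjoint for the norm of curvature operators, with eigenvalues $0,\pm1$.

\smallskip\noindent\textbf{Step 2: $|W|\le C\sigma_ie^{3f/4}$ on $\{f\le F_i\}$, and $T=O(\sigma_i)$ on bounded sets.}
At a positive maximum of $|W|e^{-3f/4}$ in $\{F_0<f<F_i\}$, equation \eqref{eq:weyl} and Kato's inequality would give
\[
-\tfrac34c\ge\Delta_f\log|W|\ge-\big(\tfrac9{16}+C\delta\big)c,
\]
which is false. So $|W|\le C(N_i+\sigma_i)e^{3f/4}$ on $\{f\le F_i\}$, where $N_i=\sup_{f\le F_0}|T|$.

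Suppose that $N_i/\sigma_i\to\infty$. By \eqref{eq:weyl} and elliptic estimates at scale $\varrho$, we have $|T|/N_i\le Ce^{3f/4}$ on each bounded set for large $i$. In the cylindrical case, \eqref{eq:T} gives locally uniform subconvergence of $T/N_i$. In the flat case, $|\nabla f|\ge\frac12d(o,\cdot)$ on bounded sets and $\Rm\to0$. The singular term in \eqref{eq:weyl} is then absorbed in the $W^{2,3}$ estimate by Hardy's inequality, and we again get locally uniform subconvergence.

The limit $T_\infty$ is non-zero, is $O(e^{3f/4})$, and satisfies $\Delta_f|T_\infty|\ge|T_\infty|$ where it does not vanish. For large $K$, the function $\Xi=K+e^{7f/8}$ satisfies $\Delta_f\Xi<\Xi$ on both model spaces. This gives a contradiction at the maximum of $|T_\infty|/\Xi$. Hence $N_i=O(\sigma_i)$, as claimed. In the cylindrical case, \eqref{eq:T} and Step 1 also give
\begin{equation}\label{eq:small}
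(\nabla f)^\perp=O(\sigma_i),\qquad \nabla_nn=O(\sigma_i)\qquad\text{in }C^1_{\rm loc}.
\end{equation}

\smallskip\noindent\textbf{Step 3: $(X,c_ig,f-F_i,z_i)$ subconverges to the Bryant soliton.}
Use the flow of $\nabla f/G$ to identify the level sets in the component of $\{F_0\le f\le F_i\}$ containing $z_i$. The level metric $h_f$ is almost round at $f=F_0$, and $\p_fh_f=2\Hess f/G$. Concavity of $c$ gives $c_i/c(f)\le1+F_i-f$. By Step 2, \eqref{eq:weyl}, and elliptic estimates, for $f\le F_i-1$ we have
\[
\p_fh_f=\big(\Theta+O(e^{2(f-F_i)/3})\big)h_f,\qquad |\Theta|\le C\delta,\qquad |\nabla^\top\Theta|_{c_ig}\le Ce^{2(f-F_i)/3}.
\]
Here the scalar $\Theta$ is a function of $f$, $G$, and $\langle\nabla G,\nabla f\rangle$, and the last bound follows from $\nabla^\top G=-2E(\nabla f)$.

Now measure lengths in $c_ig$. Consider the ball of radius $r$ in the level $F_i-L$, centered on the gradient line through $z_i$. Its image at level $f$ has radius at most $re^{C\delta(F_i-f)}$. Integrating the displayed equation shows that, on this ball, the level metric is a constant multiple of $h_{F_0}$ up to a factor $\exp O((1+r)e^{-L/2})$. It is thus comparable to a round metric of some radius $r_i(L)$, which changes with $L$ at most at the exponential rate $C\delta$. The curvature is uniformly bounded by Proposition~\ref{prop:curvature}. Any smooth limit $N$ is a non-flat steady soliton with $R\ge0$ and $R+G=1$.

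Suppose that $r_i(L)\to\infty$. Then there is no collapse. Take $L=2\log r+C$ and flow the ball backwards for time $r$. Since $\Delta f\le0$ on $N$, this sweeps out a volume at least $r^4/C$. So $N$ has Euclidean volume growth. Moreover one of $a,b$ tends to infinity, so its zero set escapes, and by \eqref{eq:grad} $N$ locally splits off a line. The three-dimensional factor has non-negative curvature \cite{Che}. But a non-flat, non-collapsed ancient flow with bounded non-negative curvature operator cannot have Euclidean volume growth \cite[11.4]{Per}.

So $r_i(L)$ is bounded along a subsequence. For large $L$, the level sphere then has bounded diameter. It meets $A$ and $B$, so there is no collapse by Lemma~\ref{lem:volume}. In $N$, the region below this sphere is an end. A non-trivial steady soliton is connected at infinity \cite{MW}, so the region above it is compact. Proposition~\ref{prop:bryant} applies, and $N$ is the Bryant soliton.

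In the flat case we are done. The function $f$ has one critical point near $o$, one in the Bryant cap, and no others, whereas all four corners are critical points.

\smallskip\noindent\textbf{Step 4: the cylindrical case.}
On bounded sets put $\phi=\langle\nabla f,n\rangle\approx z$. Its zero set $\Gamma$ divides $X$ into two parts $X_\pm$. By \eqref{eq:small}, $\phi=\pm|\nabla f|+O(\sigma_i^2)$ in $C^1$ for $1\le\pm z\le2$. Interpolate there, and extend $\phi$ by $\pm|\nabla f|$ to the rest of $X_\pm$. Since $n$ is an eigenvector of $\Hess f$, equation \eqref{eq:small} gives
\begin{equation}\label{eq:kato}
\phi^2=G+O(\sigma_i^2),\qquad |\nabla\phi|^2+\mathcal K\le|\Hess f|^2+O(\sigma_i^2).
\end{equation}
The errors are supported in $|z|\le2$. The function $\mathcal K$ is zero there, and equals $|\Hess f|^2-|\nabla|\nabla f||^2\ge0$ elsewhere.

The unit normal of $\Gamma$ is $n+O(\sigma_i)$, and $\nabla f=(\nabla f)^\perp$ on $\Gamma$. So $G$ and its normal derivative are $O(\sigma_i^2)$ on $\Gamma$. Multiplying the Bochner formula by $\lambda^{-1}=e^{\ve f}$ and integrating by parts, we obtain
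\[
\int_{X_\pm}\frac{|\Hess f|^2}\lambda\,dm=(1-2\ve)\int_{X_\pm}G\,dm+\frac\ve2\int_{X_\pm}Ge^{\ve f}(\ve G-c)\,dm+O(\sigma_i^2).
\]
By Lemma~\ref{lem:distance}(ii) and $\ve f\le\sqrt{2\ve}\,d(o,\cdot)$, the last integral converges to a positive multiple of $-\int_0^\infty z^2(z^2-1)e^{-z^2/2}dz<0$. With \eqref{eq:kato}, this yields
\[
\int_{X_\pm}\frac{|\nabla\phi|^2+\mathcal K}\lambda\,dm\le\int_{X_\pm}\phi^2\,dm+C\sigma_i^2.
\]
Multiply $\phi$ on $X_\pm$ by constants tending to $1$ so that it has mean zero. Since $\Ric+\Hess f=\lambda g$, the Brascamp--Lieb inequality gives $\int\phi^2dm\le\int\lambda^{-1}|\nabla\phi|^2dm$. Hence
\[
\int\mathcal K\,dm\le C\sigma_i^2\le CF_i^2e^{-3F_i/2}.
\]
On the Bryant cap, however, $\mathcal K\ge c_i^2/C$ on a set of volume at least $c_i^{-2}/C$ where $f=F_i+O(1)$. So $\int\mathcal K\,dm\ge e^{-F_i}/C$. This is a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:second}}\label{sec:proofs}

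\begin{proof}[Part I: existence for $\ve>0$]
By Proposition~\ref{prop:reduction} and Lemma~\ref{lem:compact}, the total Leray--Schauder degree of $\cF_\ve$ is defined and constant for $\ve\in(0,\frac12]$. At $\ve=\frac12$ the only zero is the origin, by Lemma~\ref{lem:potential} and Proposition~\ref{prop:einstein}. So the degree is $i_0$. For small $\ve>0$, the zeros in $\mathcal U$ contribute $-i_0$ by Proposition~\ref{prop:pitchfork}. There is therefore a solution outside $\mathcal U$.
\end{proof}

\begin{proof}[Part II: the limit]
By Lemma~\ref{lem:compact}, a sequence of such solutions with $\ve\to0$ subconverges to a complete shrinker $(M,g,f)$ whose compact invariant subsets embed equivariantly in $X$. In particular $g$ has the stated form, there are at most four fixed points, and $\iota$ acts on $M$. The sets $A$ and $B$ are non-empty by Lemma~\ref{lem:distance}. Every point is fixed by an orientation-reversing isometry, a reflection in $s$. This gives (ii) of \eqref{eq:FT}.

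The group $\pi_1(M)$ is finite \cite{Wyl} and surjects onto the fundamental group of the base, which is free. So the base is simply connected. Both circles bound in $M$, so $M$ is simply connected.

If $M$ were Einstein, it would be compact. The solutions would then subconverge in $\mathcal B^2$ to an Einstein metric in $\cM$ with $f=0$, lying outside $\mathcal U$. This contradicts Proposition~\ref{prop:einstein}.

Solitons are real analytic, so a local product or K\"ahler structure extends to all of $M$. A K\"ahler form and its image under a reflection are parallel forms of opposite duality, and together they give a product structure. It therefore suffices to exclude products. By the classification in dimensions at most three \cite{CCZ}, the non-Einstein products are $\bS^2\times\bR^2$, $\bS^3\times\bR$, and the Gaussian soliton on $\bR^4$. On $\bS^2\times\bR^2$, the sets $A$ and $B$ would be a sphere and a pair of planes, which $\iota$ cannot exchange. The other two are excluded by Proposition~\ref{prop:exclude}.

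Finally, if $M$ is compact, it is diffeomorphic to $X$. If it has one end, its base is a half-plane. The map $\iota$ reverses the boundary line and exchanges $A$ with $B$, so this line has one or three corners. These are the orbit structures of $\bR^4$ and of $X\setminus\{p_1\}$, respectively.
\end{proof}

\end{document}
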